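\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.54cm]{geometry}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}\renewcommand{\P}{\mathbb P}
\newcommand{\Zc}{\mathcal Z}\newcommand{\Gc}{\mathcal G}
\newcommand{\Bc}{\mathcal B}\newcommand{\Wc}{\mathcal W}
\newcommand{\dd}{\mathrm d}\newcommand{\e}{\mathrm e}\newcommand{\ii}{\mathrm i}
\newcommand{\vt}{\vartheta}\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}

\begin{document}
\title{Three-dimensional lattice gauge theories with general actions\\
and the sharp monopole threshold for confinement}
\author{Claude}
\date{Autonomous unpublished manuscript}
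\maketitle

\begin{abstract}
We prove Wilson's area law for three-dimensional lattice gauge theories with a
central $\mathrm U(1)$ and an arbitrary continuous gauge-invariant action of finite
range. It holds in every Gibbs state and for every non-zero charge, with no
assumption of smallness, smoothness or positivity in Fourier space. For the group
$\mathrm U(1)$ we also treat hard constraints. The area law holds for every bounded
plaquette weight that is positive on an arc longer than $2\pi/3$, that is, as soon
as a monopole fits into a unit cube. This constant is sharp: for a class of actions
that restrict plaquette angles to $(-\delta,\delta)$, including L\"uscher's, the area
law holds for all $\delta>\pi/3$ and fails for almost all $\delta<\pi/3$.

The proofs adapt the representation of non-convex potentials as mixtures of strictly
convex ones, due to Buchholz, Cotar and Schweiger, to periodic potentials and
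off-centre components.
\end{abstract}

\tableofcontents

\section{Introduction}

Lattice gauge theories are the statistical mechanics models used to study quark
confinement. In the simplest one, each link of $\Z^3$ carries an angle
$\theta\in\T=\R/2\pi\Z$, and the Gibbs distribution is formally
\begin{equation}\label{e:formal}
\frac1Z\prod_{p}w\big((\dd\theta)_p\big)\prod_\ell\dd\theta_\ell ,
\end{equation}
where $(\dd\theta)_p$ is the oriented sum of the angles around the plaquette $p$.
The theory satisfies the \emph{area law} if the expected holonomy of a loop decays
exponentially in the enclosed area.

Polyakov \cite{Pol} predicted that this happens at every coupling. His mechanism is a
plasma of monopoles, which are cubes emitting a flux $\pm2\pi$. It does not refer to
the form of the action, so one expects the area law for every local action that
allows monopoles. This universality statement has remained open. The existing proofs
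treat the Villain weight \cite{GM} and the Wilson weight $w=\e^{\beta\cos}$ \cite{Tom}.
Both have positive Fourier coefficients and satisfy Ginibre's inequalities, and a
general action has neither property.

For gradient interface models, Buchholz, Cotar and Schweiger \cite{BCS} recently
removed a similar structural assumption, convexity. Extending an idea from
\cite{BK,BS}, they write the Boltzmann weight as a countable mixture of uniformly
log-concave weights, regard the mixture labels as a random environment, and work in
that environment. We apply this strategy to confinement. We first describe the
decomposition that we need.

\subsection{Decomposition of continuous potentials on the torus}

Let $g_t(\vt)=\sum_{n\in\Z}\e^{-tn^2/2}\e^{\ii n\vt}$ be the Villain weight. It is the
periodised Gaussian of variance $t$, as a density with respect to normalised Haar
measure. A \emph{modulus} is a bounded non-decreasing function $\omega\ge0$ on
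$[0,\infty)$ with $\omega(0+)=0$. A function $\Phi$ on $\T^m$ has modulus $\omega$ if
$|\Phi(\vt)-\Phi(\vt')|\le\omega(\max_i\operatorname{dist}(\vt_i,\vt_i'))$.

\begin{theorem}\label{t:dec}
Given a modulus $\omega$, $k\ge1$ and $\epsilon\in(0,1)$, there is $t_0>0$ with the
following property. If $m\le k$ and $\Phi\colon\T^m\to\R$ has modulus $\omega$, then
\[
\e^{-\Phi}=\sum_{j\ge0}f_j,\qquad
f_j(\vt)=\int_{\T^m}\prod_{i=1}^m g_{t_j}(\vt_i-\alpha_i)\,u_j(\alpha)\,\dd\alpha,
\qquad f_0\ge(1-\epsilon)\e^{-\Phi},
\]
for some $t_1,t_2,\ldots>0$ and continuous functions $u_j\ge0$.
\end{theorem}

\begin{proof}
Let $f=\e^{-\Phi}$. The ratio $(g_t^{\otimes m}*f)/f$ lies between the two numbers
$\E\,\e^{\pm\omega(|\xi|_\infty)}$, where $\xi\sim\mathcal N(0,t\,\mathrm{Id}_k)$. It
therefore lies in $[1-\epsilon/2,1+\epsilon/2]$ for a suitable
$t=t_0(\omega,k,\epsilon)$. Take $u_0=(1-\epsilon/2)f$. The remainder $f-f_0$ is
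continuous, strictly positive and at most $\epsilon f$. We repeat the construction
with the remainder, using its own modulus. After $j$ steps what is left is at most
$\epsilon^jf$.
\end{proof}

The components in \cite{BCS} are even, which keeps the conditional mean at zero and
forces the potential to be monotone. Ours have arbitrary centres $\alpha$, and this
is why every continuous potential can be decomposed. The centres will turn out to be
harmless. The price is that the variances $t_j$ are not bounded below.

\subsection{Applications of the decomposition to lattice gauge theories}

\subsubsection*{New results on confinement}

Let $G$ be a compact metrisable group and $z\colon\T\to G$ a continuous homomorphism
into its centre. Let $\varrho$ be a finite-dimensional unitary representation with
$\varrho(z(\theta))=\e^{\ii q\theta}\mathrm{Id}$ for an integer $q\ne0$. An
\emph{action} is a continuous gauge-invariant real function $S$ of the link variables
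$U_\ell\in G$ in a cube $[0,r]^3$. The Hamiltonian is the sum of the translates of $S$.

Call a link or plaquette of $\Lambda_N=[-N,N]^3$ \emph{inner} if it is not contained
in the boundary of $\Lambda_N$. We write $\la\cdot\ra_{N,\xi}$ for the Gibbs measure
on the inner links, with respect to product Haar measure, when all other links are
fixed to $\xi$. Let $W_{R,T}$ be the normalised trace in $\varrho$ of the holonomy
around the rectangle $[0,T]\times[0,R]\times\{0\}$, and set
\[
\Wc(R,T)=\limsup_{N\to\infty}\ \sup_\xi\big|\la W_{R,T}\ra_{N,\xi}\big| .
\]
By the DLR equations, $\Wc$ bounds the Wilson loop in every infinite volume Gibbs
measure.

\begin{theorem}\label{t:cont}
For every action $S$ there is $c>0$, independent of $\varrho$, such that
$\Wc(R,T)\le2\e^{-cRT}$ for all $R,T\ge1$.
\end{theorem}

This covers, for $\mathrm U(1)$ and $\mathrm U(n)$ at all couplings, mixed actions
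with coefficients of either sign, improved actions containing larger loops, and the
non-smooth Manton action.

A continuous action gives positive weight to every configuration, so monopoles are
always present. The role of monopoles becomes visible once the weight may vanish. In
the next two theorems $G=\mathrm U(1)$, and the measure is \eqref{e:formal} with the
product taken over inner plaquettes. The supremum in $\Wc$ is over those $\xi$ for
which the partition function is positive.

\begin{theorem}\label{t:hard}
Let $w\colon\T\to[0,\infty)$ be bounded and measurable, and positive almost everywhere
on some arc of length greater than $2\pi/3$. Then there are $c>0$ and $R_0<\infty$
such that $\Wc(R,T)\le2\e^{-cRT}$ for all $R,T\ge R_0$ and all $q\ne0$.
\end{theorem}

If all plaquette angles lie in $(-\delta,\delta)$, the six faces of a cube can carry a
total flux $2\pi$ exactly when $\delta>\pi/3$. Excluding this is the purpose of
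L\"uscher's admissibility condition \cite{Lu}. To see that Theorem~\ref{t:hard} is
sharp, let $V\colon(-1,1)\to\R$ be continuous, even and $a$-monotone in the sense of
\cite{BCS}: the function $V(y)-ay^2/2$ is non-decreasing on $[0,1)$, for some $a>0$.
For $0<\delta\le\pi$ put
\begin{equation}\label{e:wdelta}
w_\delta(\theta)=\e^{-V(\theta/\delta)}\mathbf 1_{|\theta|<\delta},\qquad\theta\in(-\pi,\pi].
\end{equation}
L\"uscher's action corresponds to $V(y)=\beta y^2/(1-y^2)$.

\begin{theorem}\label{t:sharp}
Let $q=1$ and $\Wc^0_\delta(R)=\limsup_N|\la W_{R,R}\ra_{N,0}|$, for the weight
$w_\delta$ and the trivial boundary condition. There is an absolute constant $C$ such
that
\[
\int_0^{\pi/3}-\log\Wc^0_\delta(R)\,\dd\delta\le\frac Ca\,R\log R\qquad(R\ge2).
\]
In particular, for almost every $\delta<\pi/3$ there is $C_\delta<\infty$ such that
$\Wc^0_\delta(R)\ge\e^{-C_\delta R\log R}$ for infinitely many $R$.
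\end{theorem}

Together, the last two theorems locate a deconfinement transition exactly.

\begin{corollary}
For every $V$ as above, the theory with weight $w_\delta$ satisfies the area law for
all $\delta\in(\pi/3,\pi]$ and violates it for almost all $\delta\in(0,\pi/3)$.
\end{corollary}

\subsubsection*{State of the art on confinement in three dimensions}

At strong coupling the area law follows from a cluster expansion \cite{OS}. At
arbitrary coupling, Glimm and Jaffe \cite{GJ} obtained a logarithmic confining
potential for $\mathrm U(1)$. Fr\"ohlich \cite{Fro} transferred this to groups with a
central $\mathrm U(1)$; see Chatterjee \cite{Cha} for a short proof. G\"opfert and Mack
\cite{GM} proved the area law for the Villain action at all couplings by a multiscale
analysis of the monopole gas.

The closest earlier work is the recent preprint of Tomar \cite{Tom}, which proves the
area law for the $\mathrm U(1)$ Wilson action. It writes the Wilson weight as a
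mixture of Villain weights, reduces by Ginibre's inequality to a Villain model with a
sparse set of frozen plaquettes, and extends the analysis of \cite{GM} to that model.
We also pass through a Villain model with sparse defects, but we use no results from
\cite{GM,Tom}. Theorem~\ref{t:cont} contains the Wilson action, also for
$\mathrm U(n)$, and in view of \cite{Tom,Fro} we claim no priority for that case. What
is new is the treatment of general actions and of hard constraints. For these we know
of no previous area law outside the strong coupling regime.

Centred Gaussian mixtures have also been used for two-dimensional height functions
\cite{AHPS,DEG}. The device of treating a small rough part of an interaction as a
sparse percolation goes back to Ioffe, Shlosman and Velenik \cite{ISV}.

\subsubsection*{Outline of the proofs}

Averaging over the central circle, as in \cite{Fro,Cha}, leaves a $\T$-valued flow on
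the dual lattice. In Section~\ref{s:ext} we apply Theorem~\ref{t:dec} to each term of
its Hamiltonian. This produces a Villain model with random centres and variances, in
which edges of small variance are sparse.

Section~\ref{s:vil} gives an estimate for fixed disorder. The centres are removed by
the inequality of Messager, Miracle-Sol\'e and Pfister \cite{MMP}. A second
decomposition then creates an Ising interaction between the parities of the dual
heights. These parities have long-range order, because effective resistances are
bounded in three dimensions. The argument of Bricmont, Lebowitz and Pfister \cite{BLP}
for the Ising surface tension turns this order into a cost for each cycle that links
the loop. Section~\ref{s:geo} finds of order $RT$ such cycles avoiding the defects, and
Section~\ref{s:cont} completes the proof of Theorem~\ref{t:cont}.

No Gaussian fits under a weight that vanishes on an arc. For Theorem~\ref{t:hard} we
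therefore first integrate out large cubes that touch only at their corners. An
estimate based on random spanning trees shows that the effective weight is strictly
positive whenever $\delta>\pi/3$. Below the threshold there are no monopoles, and the
centred decomposition of \cite{BCS} applies directly. Both arguments are in
Section~\ref{s:hard}.

\subsection{Further remarks and open questions}

Proposition~\ref{p:flow} below does not require translation invariance. Hence
Theorem~\ref{t:cont} also holds for position-dependent actions with a common range and
modulus of continuity, such as actions with bounded quenched disorder.

We expect the area law to fail for every $\delta\le\pi/3$, and also for $V=0$, the
topological action of \cite{AdF}. Theorem~\ref{t:sharp} proves neither of these
statements. Our constants $c$ are far from optimal, and the method says nothing about
$\mathrm{SU}(n)$, whose centre is finite.

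\section{Extended measures}\label{s:ext}

\subsection{Definitions and notation}

Let $B$ be the set of centres of the unit cubes in $\Lambda_N$. Let $E$ be its
nearest-neighbour edges, oriented in the positive coordinate directions. We reserve
the word \emph{edge} for this dual graph. Edges correspond to inner plaquettes,
oriented by the right-hand rule, and unit squares of $(B,E)$ correspond to inner links.

Let $\Zc\subset\T^E$ be the group of flows with zero divergence, and $\dd\vt$ its
normalised Haar measure. Let $\Gc\subset\Z^E$ be the set of gradients of functions
$h\colon B\to\Z$. The unit squares generate all cycles. So $\theta\mapsto\dd\theta$
maps the angles on inner links onto $\Zc$, and it maps Haar measure to Haar measure.
Moreover,
\begin{equation}\label{e:orth}
\int_\Zc\e^{\ii\la n,\vt\ra}\dd\vt=\mathbf 1_{n\in\Gc}\qquad(n\in\Z^E).
\end{equation}

An edge is \emph{twisted} if it crosses the rectangle, and $\sigma\in\{0,1\}^E$ is the
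indicator of the twisted edges. The sum of $\theta$ around the rectangle is
$\la\sigma,\dd\theta\ra$. A cycle is \emph{odd} if it contains an odd number of twisted
edges. We always take $N$ large compared with $R$ and $T$.

A \emph{$(k,\omega)$-interaction} is a finite sum $\Phi=\sum_x\Phi_x$ with the following
properties. Each $\Phi_x\colon\T^{E_x}\to\R$ has modulus $\omega$, each $E_x\subset E$ has
at most $k$ elements, and each edge lies in at most $k$ of the sets $E_x$.

\subsection{The law of the disorder}

\begin{lemma}\label{l:ext}
Given $k,\omega$ and $p\in(0,1)$, there is $\tau>0$ with the following property. For
every $(k,\omega)$-interaction there is a finite measure $\nu$ on
$(0,\infty)^E\times\T^E$ such that
\[
\e^{-\Phi(\vt)}=\int\prod_{e\in E}g_{t_e}(\vt_e-\alpha_e)\,\nu(\dd t,\dd\alpha).
\]
Under the probability measure $\P$ proportional to
$\prod_eg_{t_e}(\vt_e-\alpha_e)\,\dd\vt\,\nu(\dd t,\dd\alpha)$ on triples
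$(\vt,t,\alpha)$ with $\vt\in\Zc$, we have
\[
\P(t_e<\tau\text{ for all }e\in F)\le p^{|F|}\qquad(F\subset E).
\]
\end{lemma}

\begin{proof}
Add a zero term for each edge, so that every edge lies in at least one and at most
$k+1$ of the sets $E_x$. Apply Theorem~\ref{t:dec} to each $\Phi_x$ and expand the
product. Let $j_x$ denote the label chosen in the term $x$.

For fixed labels and centres, each edge carries a product of translates of
$g_{s_1},\dots,g_{s_l}$, with $1\le l\le k+1$. Write each factor as a sum of Gaussians
over $2\pi\Z$, and fix the differences between the $l$ summation indices. This shows
that the product is a positive combination of translates of $g_{t_e}$, where
$1/t_e=\sum_i1/s_i$. The representation follows.

Put $\tau=t_0/(k+1)$. If $t_e<\tau$, then $j_x\ne0$ for some $x$ with $e\in E_x$. Given
$\vt$, the labels are independent, and each is non-zero with probability at most
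$\epsilon$. At most $(k+1)|F|$ terms involve $F$. On the event in question at least
$|F|/k$ of them have a non-zero label. Its probability is thus at most
$(2^{k+1}\epsilon^{1/k})^{|F|}$, and we choose $\epsilon$ small.
\end{proof}

\section{Correlation inequalities for disordered Villain models}\label{s:vil}

The goal of this section is the following estimate for fixed disorder. Effective
resistances are taken with unit conductances.

\begin{proposition}\label{p:vil}
Given $\tau,K>0$ there is $c>0$ with the following property. Let $t\in(0,\infty)^E$, and
let $H$ be a subgraph of $(B,E)$ with $t_e\ge\tau$ on its edges. Suppose that the
effective resistance in $H$ between any two of its vertices is at most $K$, and that
$H$ contains $A$ edge-disjoint odd cycles. Then for all $\alpha\in\T^E$ and $q\in\Z$,
\[
\Big|\int_\Zc\e^{\ii q\la\sigma,\vt\ra}\prod_eg_{t_e}(\vt_e-\alpha_e)\,\dd\vt\Big|
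\le\e^{-c|q|A}\int_\Zc\prod_eg_{t_e}(\vt_e-\alpha_e)\,\dd\vt .
\]
\end{proposition}

We work with the larger family of weights
\begin{equation}\label{e:v}
v_e=\cosh(s_e)\,g_{t_e}+\sinh(s_e)\,g_{t_e}(\cdot+\pi),\qquad
\hat v_e(n)=\e^{-t_en^2/2+s_e(-1)^n},
\end{equation}
where $t_e>0$ and $s_e\ge0$. For $\zeta\in\Z^E$ and $\alpha\in\R^E$, \eqref{e:orth} gives
\[
Z_v(\zeta,\alpha):=\int_\Zc\e^{\ii\la\zeta,\vt\ra}\prod_ev_e(\vt_e-\alpha_e)\,\dd\vt
=\sum_{n\in\zeta+\Gc}\e^{\ii\la\alpha,n\ra}\prod_e\hat v_e(n_e).
\]
We write $Z_g$ when all $s_e$ vanish. Let $\la\cdot\ra_\zeta$ be the probability measure
on $\zeta+\Gc$ proportional to $\prod_e\hat v_e(n_e)$. For a set of edges $P$, put
$\chi_P(n)=(-1)^{\sum_{e\in P}n_e}$, and abbreviate $\chi_e=\chi_{\{e\}}$.

\subsection{Duplicated variables}

The next lemma contains the inequality of \cite{MMP} and a version of the inequality of
Lebowitz \cite{Leb} used in \cite{BLP}. We derive both by Ginibre's method \cite{Gin}.

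\begin{lemma}\label{l:dup}
For weights of the form \eqref{e:v} and all $\zeta,\alpha,P,e$, we have
\begin{gather}
|Z_v(\zeta,\alpha)|\,Z_v(0,0)\le Z_v(\zeta,0)\,Z_v(0,\alpha),\label{e:mmp}\\
\Delta_e:=\la\chi_e\ra_0-\la\chi_e\ra_\zeta\ \ge\
\big|\la\chi_P\ra_\zeta\la\chi_P\chi_e\ra_0-\la\chi_P\chi_e\ra_\zeta\la\chi_P\ra_0\big|.
\label{e:leb}
\end{gather}
\end{lemma}

\begin{proof}
The map $(n,n')\mapsto(a,b)=(n+n',n-n')$ is a bijection from $(\zeta+\Gc)\times\Gc$ onto
the pairs $a,b\in\zeta+\Gc$ with $a-b\in2\Gc$. It transforms the weight
$\prod_e\hat v_e(n_e)\hat v_e(n'_e)$ into
\[
\mathcal K(a,b)=\mathbf 1_{a-b\in2\Gc}\prod_e\exp\Big(-\frac{t_e}4(a_e^2+b_e^2)
+2s_e\cos\frac{\pi a_e}2\cos\frac{\pi b_e}2\Big).
\]
This kernel is real, symmetric and summable. It is positive semidefinite, being a
product of positive semidefinite kernels. Write
$[\varphi,\psi]=\sum_{a,b}\mathcal K(a,b)\varphi(a)\psi(b)$.

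For $\varphi(a)=\e^{\ii\la\alpha,a\ra/2}$, the two sides of \eqref{e:mmp} are
$|[\varphi,\varphi]|$ and $[\varphi,\bar\varphi]$. So \eqref{e:mmp} is the
Cauchy--Schwarz inequality.

Next, we have $\chi_P(n)\chi_P(n')=\chi_P(a)=\chi_P(b)$ and
$\chi_e(n')-\chi_e(n)=2\sin\frac{\pi a_e}2\sin\frac{\pi b_e}2$. Hence
\[
\big(1\pm\chi_P(n)\chi_P(n')\big)\big(\chi_e(n')-\chi_e(n)\big)=\psi(a)\psi(b),\qquad
\psi(a)=(1\pm\chi_P(a))\sin\frac{\pi a_e}2 .
\]
The inequalities $[\psi,\psi]\ge0$, for the two signs, give \eqref{e:leb}.
\end{proof}

\subsection{Long-range order of the parities, and higher charges}

\begin{lemma}\label{l:lro}
Suppose that $t_e\ge\tau/2$ on the edges of $H$, and that effective resistances in $H$
are at most $K$. Then $\la\chi_P\ra_0\ge m:=\e^{-\pi^2K/\tau}$ for every path $P$ in $H$.
\end{lemma}

\begin{proof}
Let $\alpha$ be $\pi$ times the unit current flow in $H$ between the ends of $P$. Then
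$|\alpha|^2\le\pi^2K$ and $\chi_P(n)=\e^{\ii\la\alpha,n\ra}$ for $n\in\Gc$. Let $\E$ refer
to the probability measure on $\Zc$ proportional to $\prod_ev_e(\vt_e)$, which is
invariant under $\vt\mapsto-\vt$. By Jensen's inequality and the evenness of $v_e$,
\[
\la\chi_P\ra_0=\E\prod_e\frac{v_e(\vt_e-\alpha_e)}{v_e(\vt_e)}
\ge\exp\Big(\frac12\sum_e\E\log
\frac{v_e(\vt_e+\alpha_e)\,v_e(\vt_e-\alpha_e)}{v_e(\vt_e)^2}\Big).
\]
Each $v_e$ is a positive combination of Gaussians of variance $t_e$, so
$(\log v_e)''\ge-1/t_e$. The exponent is therefore at least $-|\alpha|^2/\tau$.
\end{proof}

For higher charges we use the discrete Pr\'ekopa--Leindler inequality of Klartag and
Lehec \cite{KL}; see also \cite{HKS}. It states that if
$f_1,\dots,f_4\colon\Z^d\to[0,\infty)$ satisfy
$f_1(x)f_2(y)\le f_3(\lfloor\frac{x+y}2\rfloor)f_4(\lceil\frac{x+y}2\rceil)$ for all $x,y$,
with coordinatewise rounding, then $\sum f_1\sum f_2\le\sum f_3\sum f_4$.

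\begin{lemma}\label{l:charge}
For all $q\in\Z$ we have
$Z_g(q\sigma,0)/Z_g(0,0)\le\big(Z_g(\sigma,0)/Z_g(0,0)\big)^{|q|}$.
\end{lemma}

\begin{proof}
Parametrise $\Gc$ by integer functions that vanish at one fixed vertex. Given two such
functions $h,h'$, let $h^-$ and $h^+$ be $(h+h')/2$ rounded down and up. On each edge,
the integers $\nabla h^\pm+q\sigma$ differ by at most one. Their sum equals the sum of
$\nabla h+(q+1)\sigma$ and $\nabla h'+(q-1)\sigma$, so their sum of squares is no larger.
The inequality above gives
\[
Z_g((q+1)\sigma,0)\,Z_g((q-1)\sigma,0)\le Z_g(q\sigma,0)^2 .
\]
Thus $q\mapsto Z_g(q\sigma,0)$ is log-concave. It is also even, and the claim follows.
\end{proof}

\subsection{Proof of the estimate for fixed disorder}

\begin{proof}[Proof of Proposition~\ref{p:vil}]
By \eqref{e:mmp} and Lemma~\ref{l:charge}, we may assume that $\alpha=0$ and $q=1$.

\textbf{Step 1: A second decomposition.}
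Define $s_0>0$ by $\tanh s_0=\frac12\min g_{\tau/2}/\max g_{\tau/2}$. Then
\[
u=\cosh(s_0)\,g_{\tau/2}-\sinh(s_0)\,g_{\tau/2}(\cdot+\pi)
\]
is positive, and $\hat u(n)=\e^{-\tau n^2/4-s_0(-1)^n}$. For $0\le s\le s_0$, let $v^s$ be
given by \eqref{e:v}, with parameters $(t_e-\tau/2,s)$ on the edges of $H$ and $(t_e,0)$
on the other edges. Put $Q(s)=Z_{v^s}(\sigma,0)/Z_{v^s}(0,0)$, so that $Q(0)\le1$.

On the edges of $H$ we have $g_{t_e}=v^{s_0}_e*u$. We integrate \eqref{e:mmp} for
$v^{s_0}$ against $\prod_{e\in H}u(\alpha_e)\dd\alpha_e$, with $\alpha_e=0$ off $H$. This gives
\[
Z_g(\sigma,0)\le Q(s_0)\,Z_g(0,0).
\]

\textbf{Step 2: The cost of an odd cycle.}
Fix $s$, and apply Lemma~\ref{l:dup} to $v^s$ with $\zeta=\sigma$. We have
$(\log Q)'(s)=-\sum_{e\in H}\Delta_e$, and every $\Delta_e$ is non-negative.

Let $e_1,\dots,e_l$ be the successive edges of an odd cycle in $H$. Set
$P_j=\{e_1,\dots,e_j\}$ and $r_j=\la\chi_{P_j}\ra_\sigma/\la\chi_{P_j}\ra_0$. Then $r_0=1$.
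Since the cycle is odd, $\chi_{P_l}$ equals $-1$ on $\sigma+\Gc$ and $1$ on $\Gc$, so
$r_l=-1$. By \eqref{e:leb} and Lemma~\ref{l:lro}, $|r_j-r_{j-1}|\le\Delta_{e_j}/m^2$. Hence
$\sum_j\Delta_{e_j}\ge2m^2$.

Summing over the $A$ cycles and integrating in $s$, we obtain
$Q(s_0)\le\e^{-2s_0m^2A}$.
\end{proof}

\section{Geometry of the disorder}\label{s:geo}

We now construct the graph $H$. The failure probability has to be exponentially small
in the area, although bounded resistance is not a local property.

\begin{proposition}\label{p:geo}
There are absolute constants $p>0$ and $K<\infty$ with the following property. Let
$\Bc\subset E$ be a random set with $\P(F\subset\Bc)\le p^{|F|}$ for all $F\subset E$. With
probability at least $1-\e^{-RT}-o(1)$, there is a subgraph $H$ that uses no edge of
$\Bc$, has all effective resistances at most $K$, and contains at least $RT/8$
edge-disjoint odd cycles. Here $o(1)\to0$ as $N\to\infty$, uniformly in the law of $\Bc$.
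\end{proposition}

Write $\partial D$ for the set of edges with exactly one end in $D\subset B$. We use the
isoperimetric inequality for a cubic box \cite{BL}: there is an absolute constant
$c_0>0$ such that $|\partial D|\ge c_0|D|^{2/3}$ whenever $|D|\le|B|/2$. The first step
below, removing sets with a poor boundary, is in the spirit of Vir\'ag \cite{Vir}.

\begin{proof}
\textbf{Step 1: Pruning.}
Initially all vertices are \emph{alive}. An edge is \emph{live} if it is not in $\Bc$
and both of its ends are alive. Call a non-empty set $D\subset B$ \emph{removable} if
\begin{itemize}
\item[(i)] $D$ and $B\setminus D$ are connected, and $|D|\le|B|/2$;
\item[(ii)] the end in $D$ of each edge of $\partial D$ is alive;
\item[(iii)] fewer than $|\partial D|/4$ edges of $\partial D$ are live.
\end{itemize}
As long as there is a removable set, choose one and declare all its vertices dead. By
(ii) the process stops. Let $D_1,D_2,\dots$ be the chosen sets, and let $H$ consist of
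the vertices that remain alive and the edges that remain live. Put
$\Gamma=\Bc\cup\bigcup_j\partial D_j$. A cycle that avoids $\Gamma$ lies in $H$ or inside
some $D_j$.

\textbf{Step 2: Resistances in $H$.}
For a set $Y$ of vertices of $H$, let $\partial_HY$ be its edge boundary in $H$. Suppose
first that $Y$ is connected in $H$.

If $B\setminus Y$ has a component $O$ with $|O|\ge|B|/2$, then $D=B\setminus O$ satisfies
(i) and (ii). So it violates (iii), and
$|\partial_HY|\ge|\partial D|/4\ge c_1|Y|^{2/3}$, where $c_1=c_0/4$.

Otherwise, each component $Y'$ of $H\setminus Y$ lies in a component $O$ of $B\setminus Y$
with $|O|<|B|/2$. The set $B\setminus O$ is connected, so the previous case applies to
$Y'$. Summing over $Y'$ gives $|\partial_HY|\ge c_1|H\setminus Y|^{2/3}$. Here and below,
cardinalities of subgraphs count vertices.

Splitting a general $Y$ into components, we conclude that
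$|\partial_HY|\ge c_1|Y|^{2/3}$ whenever $|Y|\le|H|/2$. Let $f\ge0$ be supported on at
most half of the vertices of $H$. Integration over level sets gives
$\|f\|_{3/2}\le c_1^{-1}\|\nabla f\|_1$, where gradients are taken along the edges of
$H$. We apply this to $f^4$ and use the Cauchy--Schwarz inequality:
\[
\|f\|_6^4\le4\sqrt6\,c_1^{-1}\|\nabla f\|_2\|f\|_6^3,\qquad\text{so}\qquad
\|f\|_\infty\le10c_1^{-1}\|\nabla f\|_2 .
\]
Given any function $h$ on $H$, take for $f$ the positive and negative parts of $h$ minus
a median. This gives $|h(x)-h(y)|\le20c_1^{-1}\|\nabla h\|_2$. By Dirichlet's principle,
all resistances in $H$ are at most $K=400/c_1^2$.

\textbf{Step 3: Clusters of $\Gamma$.}
Call two edges adjacent if they lie on a common unit square. Each edge has at most $12$
neighbours. We call the components of $\Gamma$ for this relation \emph{clusters}.

Each $\partial D_j$ lies in a single cluster, by the following argument from \cite{Tim}.
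A component of $\partial D_j$ meets every unit square, and hence every cycle, in an even
number of edges. So it is the boundary of a vertex set. By (i) it must be all of
$\partial D_j$.

We claim that at least half of the edges of any cluster $\mathcal C$ belong to $\Bc$. By
(ii), an edge belongs to at most two of the sets $\partial D_j$, one for each of its
ends. Let $e\in\mathcal C\setminus\Bc$, and let $j$ be minimal with $e\in\partial D_j$.
Just before step $j$, the end of $e$ in $D_j$ is alive. The other end is alive too, as
otherwise $e$ would lie in an earlier $\partial D_i$. So $e$ is live at that time, and
(iii) yields
\[
|\mathcal C\setminus\Bc|\le\frac14\sum_{j:\ \partial D_j\subset\mathcal C}|\partial D_j|
\le\frac12|\mathcal C| .
\]

Fix $F\subset E$. A set of $l$ edges all of whose components meet $F$ is determined by
at most $|F|+12l$ successive membership queries. So there are at most $2^{|F|+12l}$ such
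sets. For each of them, the probability that at least half of its edges lie in $\Bc$ is
at most $2^lp^{l/2}$. If $\lambda:=2^{13}\sqrt p\le\frac12$, it follows that
\begin{equation}\label{e:tail}
\P(\text{the clusters meeting $F$ contain at least $l$ edges in total})
\le2^{|F|+1}\lambda^{l}\qquad(l>0).
\end{equation}
If some $D_j$ contains a full coordinate line of $B$, then
$|\partial D_j|\ge c_0(2N)^{2/3}$. By \eqref{e:tail} and a union bound over $E$, this has
probability $o(1)$. We exclude this event from now on.

\textbf{Step 4: Odd cycles in one plane.}
For $0\le i<T$, let $\Pi_i$ be the planar grid formed by the vertices and edges of $B$ in
the plane $x_1=i+\frac12$. Its faces are centred at integer points $(x_2,x_3)$. Its
twisted edges are the $R$ edges crossed by the straight path from the face $(0,0)$ to
the face $(R,0)$. Call $\Pi_i$ \emph{defective} if it does not contain at least $R/4$
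edge-disjoint odd cycles of $H$. We show that a defective plane has a \emph{witness}.
This is an integer $\ell\ge R/4$ together with a set $F_i$ of at most $\ell$ edges, taken
from a deterministic list of at most $20^\ell$ sets, such that the clusters meeting
$F_i$ contain at least $\ell/2$ edges of $\Pi_i$.

Consider paths of faces in $[-R,R]^2$. Crossing an edge costs $0$ if the edge is in
$\Gamma$, and $1$ otherwise. Let $\rho(f)$ be the least cost of reaching the face $f$ from
$(0,0)$, and let $n_i=\min\{\rho(f):|f|_\infty=R\}$.

Suppose that $n_i<R/2$. A self-avoiding optimal path has length $\ell\ge R$, and at least
half of the edges that it crosses are in $\Gamma$. Take $F_i$ to be the set of crossed
edges. There are at most $4^\ell$ possibilities.

Suppose that $n_i\ge R/2$. For $0\le l<n_i$, consider the edges that separate
$\{\rho\le l\}$ from the other faces. These edge sets are disjoint and avoid $\Gamma$. Each
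has even degrees and an odd number of twisted edges, and so contains an odd cycle. This
cycle lies in $(-R,R)^2$, so it surrounds the face $(0,0)$. As $\Pi_i$ is defective, more
than $R/4$ of these cycles lie inside sets $D_j$. They use distinct twisted edges. One of
them therefore meets more than $R/4$ columns of $\Pi_i$.

Let $Y$ be the component of $D_j\cap\Pi_i$ that contains this cycle, and let $\ell$ be the
number of edges of $\Pi_i$ with exactly one end in $Y$. These edges belong to
$\partial D_j$. Every row and every column that meets $Y$ contains one of them, since
$D_j$ contains no full line. Hence $\ell>R/4$ and $Y\subset[-\ell,\ell]^2$. Let $F_i$
consist of one of these edges. There are at most $16\ell^2$ possibilities, and the
cluster of this edge contains all of $\partial D_j$. Since $4^\ell+16\ell^2\le20^\ell$, we
have a witness in both cases.

\textbf{Step 5: Conclusion.}
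Suppose that at least $T/2$ planes are defective. The integers $\ell$ in their witnesses
have a sum $M\ge RT/8$. Given $M$, there are at most $2^T\le2^{8M}$ choices for the set of
planes, $2^M$ for the integers, and $20^M$ for the sets $F_i$. The union of the $F_i$ has
at most $M$ edges, and the clusters meeting it contain at least $M/2$ edges. By
\eqref{e:tail}, the probability of this situation is at most
\[
\sum_{M\ge RT/8}2\big(20\cdot2^{10}\sqrt\lambda\big)^M\le\e^{-RT},
\]
provided that $p$ is a sufficiently small absolute constant. In the remaining case, at
least $T/2$ planes each contain at least $R/4$ edge-disjoint odd cycles of $H$.
\end{proof}

\section{The area law for continuous actions}\label{s:cont}

\begin{proposition}\label{p:flow}
Given $k$ and $\omega$ there is $c>0$ such that, for every $(k,\omega)$-interaction $\Phi$
and every integer $q\ne0$,
\[
\Big|\int_\Zc\e^{\ii q\la\sigma,\vt\ra}\e^{-\Phi(\vt)}\dd\vt\Big|
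\le\big(2\e^{-cRT}+o(1)\big)\int_\Zc\e^{-\Phi(\vt)}\dd\vt .
\]
Here $o(1)\to0$ as $N\to\infty$, uniformly in $\Phi$ and $q$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{l:ext} with the constant $p$ from Proposition~\ref{p:geo}, and put
$\Bc=\{e:t_e<\tau\}$. The ratio of the two integrals is at most
$\E\big|\E(\e^{\ii q\la\sigma,\vt\ra}\mid t,\alpha)\big|$. On the event in
Proposition~\ref{p:geo}, the conditional expectation has modulus at most $\e^{-c'RT/8}$,
where $c'$ is the constant from Proposition~\ref{p:vil}. On the complement we bound it by
$1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:cont}]
Let $\mathcal H$ be the Hamiltonian in $\Lambda_N$ with boundary condition $\xi$. For
angles $\theta$ on the inner links, extended by zero, write
$U^\theta_\ell=U_\ell z(\theta_\ell)$. The map $U\mapsto U^\theta$ preserves Haar measure,
and it multiplies $W_{R,T}$ by $\e^{\ii q\la\sigma,\dd\theta\ra}$. We average over $\theta$
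in both the numerator and the denominator of $\la W_{R,T}\ra_{N,\xi}$. As
$|W_{R,T}|\le1$, this gives
\begin{equation}\label{e:avg}
|\la W_{R,T}\ra_{N,\xi}|\le\sup_U
\frac{\big|\int\e^{\ii q\la\sigma,\dd\theta\ra}\e^{-\mathcal H(U^\theta)}\prod_\ell\dd\theta_\ell\big|}
{\int\e^{-\mathcal H(U^\theta)}\prod_\ell\dd\theta_\ell}.
\end{equation}

Fix a spanning tree of the links of $[0,r]^3$, and write each fundamental cycle as an
integer combination of plaquettes of this cube. This defines an integer matrix $J$ such
that $\theta-J\dd\theta$ is a gradient on the cube. By gauge invariance,
$S(U^\theta)=S(U^{J\dd\theta})$. The function $\vt\mapsto S(U^{J\vt})$ of the plaquette
angles has a modulus $\omega$ that does not depend on $U$, by uniform continuity.

The same holds for all translates of $S$, and $\dd\theta$ vanishes on plaquettes that are
not inner. So $\mathcal H(U^\theta)=\Phi(\dd\theta)$ for a $(k,\omega)$-interaction $\Phi$,
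with $k=3(r+1)^3$. We apply Proposition~\ref{p:flow} in \eqref{e:avg} and let
$N\to\infty$.
\end{proof}

\section{Hard constraints}\label{s:hard}

\subsection{Above the threshold}

A \emph{block of side $L$} is a translate of the graph $\{0,\dots,L\}^3$. We write $E_b$
for the edge set of a block $b$, and $\Zc_b$ for its group of divergence-free $\T$-valued
flows. The next lemma is the source of the constant $\pi/3$.

\begin{lemma}\label{l:block}
Let $\delta>\pi/3$, and let $b$ be a block of side $L$ with
$\frac13+\frac2L<\frac\delta\pi$. For every $\beta\in\T^{E_b}$ there is $\eta\in\Zc_b$ such
that $\beta_e+\eta_e\in(-\delta,\delta)$ modulo $2\pi$ for all $e\in E_b$.
\end{lemma}

\begin{proof}
Put $\kappa'=\frac13+\frac2L$, and fix $\kappa\in(\kappa',\delta/\pi)$.

\textbf{Step 1: A random spanning tree.}
Choose a root uniformly in $b$. Join every other vertex to a uniformly chosen neighbour
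that is closer to the root. This gives a spanning tree. A given edge can be selected only
by its end that is farther from the root. It is then selected with probability $1/3$,
unless the root shares one of the two transverse coordinates of the edge. So every edge
is in the tree with probability at most $\kappa'$. Consequently, for every
$y\in[0,\infty)^{E_b}$ there is a spanning tree $\mathcal T$ with
$y(\mathcal T):=\sum_{e\in\mathcal T}y_e\le\kappa'\sum_ey_e$.

\textbf{Step 2: Choice of conductances.}
We use the maximum entropy method for spanning trees, as in \cite{AGMOS}. By Step 1,
\[
\psi(y)=\log\sum_{\mathcal T}\e^{-y(\mathcal T)}+\kappa\sum_ey_e
\ge(\kappa-\kappa')\sum_ey_e .
\]
So $\psi$ attains its minimum on $[0,\infty)^{E_b}$, and $\partial_e\psi\ge0$ at a
minimiser $y$. This says that the weighted spanning tree with conductances
$c_e=\e^{-y_e}$ contains each edge with probability at most $\kappa$. By Kirchhoff's
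formula \cite[Chapter~4]{LP}, this probability equals $c_e\mathcal R_e$, where
$\mathcal R_e$ is the effective resistance between the ends of $e$ for these
conductances. Thus $c_e\mathcal R_e\le\kappa$.

\textbf{Step 3: A flow of least energy.}
Consider the real flows $F$ with $\operatorname{div}F=\operatorname{div}\beta$ modulo $2\pi$.
They form a non-empty closed set. Choose one that minimises $(F,F)=\sum_eF_e^2/c_e$. It is
orthogonal to all divergence-free real flows.

Let $I^e$ be the unit current flow between the ends of $e$. Then
$(I^e,I^e)=\mathcal R_e$. Also $(F,I^e)=F_e/c_e$, because $I^e-\mathbf 1_e$ is
divergence-free. The flows $F\pm2\pi I^e$ are competitors, so
$4\pi|F_e|/c_e\le4\pi^2\mathcal R_e$. Hence $|F_e|\le\pi\kappa<\delta$, and
$\eta=F-\beta$ modulo $2\pi$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:hard}]
Let $2\delta>2\pi/3$ be the length of the arc, and fix $L$ as in Lemma~\ref{l:block}. For
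any boundary condition there is $\beta\in\T^E$ such that
\[
|\la W_{R,T}\ra_{N,\xi}|=\frac{|I(q)|}{I(0)},\qquad
I(q)=\int_\Zc\e^{\ii q\la\sigma,\vt\ra}\prod_{e\in E}w(\beta_e+\vt_e)\,\dd\vt .
\]

\textbf{Step 1: The effective weight of a block.}
For a block $b$ of side $L$ or $2L$, define
\[
\Psi_b(\beta')=\int_{\Zc_b}\prod_{e\in E_b}w(\beta'_e+\eta_e)\,\dd\eta,\qquad
\beta'\in\T^{E_b}.
\]
Each $\eta_e$ is uniform on $\T$, since $e$ lies on a cycle of $b$. As $w$ is bounded and
translations are continuous in $L^1(\T)$, the function $\Psi_b$ is continuous.

Apply Lemma~\ref{l:block} to $\beta'$ minus the midpoint of the arc. It shows that the open
set of those $\eta$ for which every $\beta'_e+\eta_e$ lies in the interior of the arc is
non-empty. The integrand is positive almost everywhere on this set, so $\Psi_b>0$. There
are only two such functions, one for each side length. Hence the functions $-\log\Psi_b$
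have a common modulus $\omega$ that depends only on $w$.

\textbf{Step 2: The arrangement of blocks.}
Identify the dual lattice with $\Z^3$ by a translation, to be chosen below. Consider the
\emph{small} blocks $3Ly+\{0,\dots,L\}^3$ and the \emph{large} blocks
$3Ly+\{L,\dots,3L\}^3$, for $y\in\Z^3$. They are pairwise edge-disjoint.

Define a coarse lattice with vertices $3Ly+(L,L,L)$, whose edges are the straight segments
of length $3L$ between neighbouring vertices. Each coarse edge runs for $2L$ steps along a
large block and then for $L$ steps along a small block. Each block contains parts of
exactly three coarse edges.

Choose the vertical translation so that the twisted edges join the heights $0$ and $1$.
Then no large block contains a twisted edge. In each horizontal direction, choose the
translation so that neither of the two corresponding sides of the rectangle passes through
an interval $3Lj+[0,L]$, $j\in\Z$. Each side excludes $L$ of the $3L$ translations, so this
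is possible. In any small block, the twisted edges now form either the empty set or a full
horizontal layer. It follows that
\begin{equation}\label{e:noflux}
\la\sigma,\eta\ra=0\qquad\text{for every block $b$ of the arrangement and every }\eta\in\Zc_b .
\end{equation}
The coarse edges that cross the rectangle are the twisted edges $\sigma'$ of a coarse
rectangle, with sides $R'\ge\lfloor R/3L\rfloor$ and $T'\ge\lfloor T/3L\rfloor$. If
$R,T\ge R_0:=3L$, then $R'T'\ge RT/(36L^2)$.

\textbf{Step 3: Coarse-graining.}
Take a cubic box of the coarse lattice, placed around the coarse rectangle as in
Section~\ref{s:ext}. Let its size tend to infinity with $N$, slowly enough that all blocks
containing parts of its edges lie in $B$. Below, $b$ runs over these blocks. Let $\Zc'$ be
the group of divergence-free flows on the coarse box. Spreading $\vt'\in\Zc'$ along the
segments gives a flow $\iota\vt'\in\Zc$. It is supported on the blocks, and
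$\la\sigma,\iota\vt'\ra=\la\sigma',\vt'\ra$.

In the integral $I(q)$, replace $\vt$ by $\vt+\iota\vt'+\sum_b\eta_b$, and average over
$\vt'\in\Zc'$ and $\eta_b\in\Zc_b$. By \eqref{e:noflux} and edge-disjointness,
\[
I(q)=\int_\Zc\e^{\ii q\la\sigma,\vt\ra}\prod_{e\notin\bigcup_bE_b}w(\beta_e+\vt_e)
\bigg[\int_{\Zc'}\e^{\ii q\la\sigma',\vt'\ra}
\prod_b\Psi_b\big((\beta+\vt+\iota\vt')|_{E_b}\big)\,\dd\vt'\bigg]\dd\vt .
\]
For fixed $\beta$ and $\vt$, the sum $-\sum_b\log\Psi_b$ is a $(3,\omega)$-interaction in the
variable $\vt'$. By Proposition~\ref{p:flow}, the modulus of the bracket is at most
$2\e^{-cR'T'}+o(1)$ times its value at $q=0$. Therefore
$|I(q)|\le(2\e^{-cR'T'}+o(1))I(0)$, uniformly in $\beta$, and the theorem follows.
\end{proof}

\subsection{Below the threshold}

\begin{proof}[Proof of Theorem~\ref{t:sharp}]
\textbf{Step 1: Absence of monopoles.}
Let $\delta\le\pi/3$. Lift the plaquette angles to $F\in(-\delta,\delta)^E$. The divergence
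of $F$ lies in $2\pi\Z$ and has modulus less than $6\delta\le2\pi$, so it vanishes. Hence
$F=\delta Y$, where $Y$ has density proportional to
$\prod_e\e^{-V(Y_e)}\mathbf 1_{|Y_e|<1}$ on the space $\Zc_\R$ of real divergence-free
flows. The law of $Y$ does not depend on $\delta$. With $X=\la\sigma,Y\ra$, we obtain
\[
\la W_{R,R}\ra_{N,0}=\varphi_N(\delta),\qquad\varphi_N(\zeta):=\E\,\e^{\ii\zeta X}.
\]
Since $X$ is bounded, $\varphi_N$ is an entire function.

\textbf{Step 2: Gaussian domination.}
We use the layer-cake decomposition from \cite[Section~1.1]{BCS}. By $a$-monotonicity,
there is a finite measure $\rho$ on $(0,1]$ with
\[
\e^{-V(y)}\mathbf 1_{|y|<1}=\int\e^{-ay^2/2}\mathbf 1_{|y|<\kappa}\,\rho(\dd\kappa).
\]
Given the labels $\kappa_e$, the law of $Y$ is the Gaussian measure
$\gamma\propto\e^{-a|Y|^2/2}$ on $\Zc_\R$, conditioned on a symmetric convex set $O$.
Anderson's inequality \cite{And} states that $\gamma(O+y)\le\gamma(O)$ for all
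$y\in\Zc_\R$. Completing the square and averaging over the labels, we get
\begin{equation}\label{e:subg}
\E\,\e^{sX}\le\e^{s^2\Sigma/2a}\quad(s\in\R),\qquad
\Sigma=\min_{h\colon B\to\R}|\sigma-\nabla h|^2 .
\end{equation}
Here $\Sigma$ is the squared norm of the orthogonal projection of $\sigma$ onto $\Zc_\R$.

To bound $\Sigma$, consider a vertical column through the square, at horizontal
$\ell^\infty$-distance $d\ge1$ from the nearest column outside the square. At height
$j+\frac12$ in this column, $j\ge0$, put $h=(1-j/d)_+$. Put $h=0$ at all other vertices.
Then $\sigma-\nabla h$ vanishes on the twisted edges. Among the edges that touch a given
column, it is non-zero on $O(d)$ edges, and there it is $O(1/d)$. At most $4R$ columns have
a given value of $d$, so $\Sigma\le C R\log R$.

\textbf{Step 3: Subharmonicity.}
The function $\log|\varphi_N|$ is subharmonic and bounded above on the strip
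$0\le\operatorname{Im}\zeta\le2$. It is at most $0$ on the real axis. By \eqref{e:subg}, it
is at most $2\Sigma/a$ on the line $\operatorname{Im}\zeta=2$. Moreover,
$\varphi_N(\ii)=\E\,\e^{-X}\ge1$, since $X$ is symmetric.

Harmonic measure from the point $\ii$ has density $1/(4\cosh(\pi x/2))$ on each boundary
line, and gives each line mass $1/2$. Hence
\[
\int_\R\frac{-\log|\varphi_N(x)|}{4\cosh(\pi x/2)}\,\dd x\le\frac\Sigma a .
\]
The integrand is non-negative. We restrict the integral to $(0,\pi/3)$ and apply Fatou's
lemma as $N\to\infty$. This proves the first assertion. A second application of Fatou's
lemma shows that $\liminf_R\big(-\log\Wc^0_\delta(R)\big)/(R\log R)$ is finite for almost
every $\delta\in(0,\pi/3)$.
\end{proof}

\end{document}
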